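\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\MR}{M_{\mathcal R}}
\newcommand{\EE}{\mathbb E}
\newcommand{\ls}{\lesssim}

\begin{document}

\title{Bump conditions for the strong maximal function with arbitrary weights}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Liu and Luque proved a two weight inequality for the strong maximal function under an Orlicz bump of class $B_p^*$, assuming that one weight satisfies a Tauberian condition $(A)$. We remove this assumption, in every dimension and for every $1<p<\infty$, at the cost of a power of $\log\log$ in the $B_p^*$ integral. This covers all power bumps and the optimal range of logarithmic bumps. An example in the plane shows that such a factor is needed when $p>4$. We also prove the endpoint Fefferman--Stein inequality for the strong maximal function for arbitrary weights, with no loss.
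\end{abstract}

\maketitle

\section{Introduction}

The two weight problem for the Hardy--Littlewood maximal operator was solved by Sawyer \cite{S} by means of a testing condition. Neugebauer \cite{N} and P\'erez \cite{P2} found sufficient conditions that are easier to check. P\'erez's condition is
\begin{equation}\label{bump}
\Big(\frac1{|R|}\int_R u^p\Big)^{1/p}\|v^{-1}\|_{\Phi,R}\le K
\end{equation}
for all cubes $R$. Here $\|\cdot\|_{\Phi,R}$ is the normalized Luxemburg norm, and the complementary function $\bar\Phi$ of the Young function $\Phi$ satisfies $\int_1^\infty\bar\Phi(t)t^{-p-1}dt<\infty$. Nothing else is asked of the weights.

This paper concerns the strong maximal function
\[
\MR f(x)=\sup_{R\ni x}\frac1{|R|}\int_R|f|,\qquad x\in\mathbb R^n,\quad n\ge2,
\]
where $R$ runs over the rectangles with sides parallel to the axes. The relevant Young functions are the following.

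\begin{definition}
For $\gamma\ge0$ let $\Phi_{n,\gamma}(t)=t[\log(e+t)]^{n-1}[\log\log(e^e+t)]^\gamma$. A Young function $\Psi$ belongs to $B^*_{p,\gamma}$ if
\[
\int_1^\infty\frac{\Phi_{n,\gamma}(\Psi(t))}{t^p}\,\frac{dt}t<\infty .
\]
We write $\Phi_n=\Phi_{n,0}$ and $B_p^*=B^*_{p,0}$.
\end{definition}

The class $B_p^*$ is due to Liu and Luque \cite{LL}. Extending the power bump theorem of \cite{P1}, they proved that $\MR:L^p(v^p)\to L^p(u^p)$ if \eqref{bump} holds for all rectangles, $\bar\Phi\in B_p^*$, and $w=u^p$ satisfies
\[
w(\{\MR\chi_E>\alpha\})\le c\,w(E)\quad\text{for some $0<\alpha<1$ and all sets $E$.}\tag{$A$}
\]
They also proved that a theorem valid for all pairs of weights requires $\bar\Phi\in B_p^*$, and they raised the problem of weakening $(A)$. Hagelstein, Luque and Parissis \cite{HLP} later showed that $(A)$ is equivalent to the $A_\infty$ condition over rectangles. It is therefore a serious restriction. Our main result dispenses with it.

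\begin{theorem}\label{main}
Let $1<p<\infty$.
\begin{itemize}
\item[(i)] Let $n\ge2$, $\gamma=2n^3+(2n+1)(p+1)$ and $\bar\Phi\in B^*_{p,\gamma}$. If $(u,v)$ is any pair of weights satisfying \eqref{bump} for all rectangles, then
\[
\int_{\mathbb R^n}(u\MR f)^p\le C_{n,p,\Phi}K^p\int_{\mathbb R^n}(v|f|)^p .
\]
\item[(ii)] Let $n=2$, $p>4$ and $0\le\gamma<p-4$. There are a Young function $\Phi$ with $\bar\Phi\in B^*_{p,\gamma}$ and a pair $(u,v)$ satisfying \eqref{bump} for all rectangles, such that $\MR$ is unbounded from $L^p(v^p)$ to $L^p(u^p)$.
\end{itemize}
\end{theorem}

Part (i) applies to every power bump. For $\Phi(t)\sim t^{p'}\log^b(e+t)$, both $\bar\Phi\in B^*_{p,\gamma}$ and $\bar\Phi\in B_p^*$ mean that $b>n/(p-1)$. Combined with the necessity result of \cite{LL}, this shows that \emph{the logarithmic bump suffices for all pairs of weights if and only if $b>n/(p-1)$}.

Part (ii) shows that the theorem of Liu and Luque becomes false if $(A)$ is simply deleted. It also shows that, in the plane, the best exponent $\gamma$ grows linearly in $p$. We do not determine that exponent, nor whether $\gamma=0$ is admissible when $p\le4$ or $n\ge3$.

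Condition $(A)$ also appears in the Fefferman--Stein inequality of \cite[Theorem 2.1(iv)]{LL}. There it can be deleted at no cost.

\begin{theorem}\label{FS}
For every weight $w$ on $\mathbb R^n$ and every $t>0$,
\begin{equation}\label{endpoint}
w(\{\MR f>t\})\le C_n\int\Phi_n(|f|/t)\,\MR w .
\end{equation}
If $1<p<\infty$ and $\Psi\in B_p^*$, then $M^{\mathcal R}_\Psi f(x)=\sup_{R\ni x}\|f\|_{\Psi,R}$ satisfies
\begin{equation}\label{FSp}
\int(M^{\mathcal R}_\Psi f)^pw\le C_{n,p,\Psi}\int|f|^p\MR w .
\end{equation}
\end{theorem}

For $A_\infty$ weights, \eqref{endpoint} is due to Mitsis \cite{Mi} when $n=2$ and to Luque and Parissis \cite{LP} in general. The case $\Psi(t)=t$ of \eqref{FSp} answers \cite[Problem 1.1]{ST}. Saito and Tanaka \cite{ST} and Tanaka \cite{T} treated arbitrary weights with a composition of maximal operators in place of $\MR w$.

The earlier proofs select rectangles with small overlap in Lebesgue measure and use $(A)$ to recover the discarded ones. We select according to $w$ instead. The hypothesis forces the averages of $f$ to drop where $w$ concentrates, so each selected rectangle can be charged to an oscillation of $f$. The work lies in counting these oscillations.

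Section~\ref{s2} contains three lemmas on dyadic rectangles. In Section~\ref{s3} we state a weak type estimate (Theorem~\ref{key}) and deduce Theorem~\ref{main}(i). Sections~\ref{s4} and~\ref{s5} prove Theorem~\ref{main}(ii) and Theorem~\ref{FS}. The last section proves Theorem~\ref{key}.

\section{Estimates for dyadic rectangles}\label{s2}

We write $g(E)=\int_Eg$ and $\av g_E=g(E)/|E|$. By the one-third trick, $\MR$ is at most $6^n$ times the maximum of the maximal operators of $3^n$ product dyadic grids. By monotone convergence and scaling, it suffices to prove our distributional estimates in the following \emph{finite model}, with constants independent of $L$.

A rectangle is a dyadic rectangle $Q\subset[0,1)^n$ with sides $2^{-s_j(Q)}$, $0\le s_j(Q)\le L$, and $M$ is the associated maximal operator. Cubes of side $2^{-L}$ are \emph{cells}. Functions are constant on cells unless we say otherwise. In this section $n\ge1$.

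Let $E^j_s$ be the dyadic conditional expectation of generation $s$ in the $j$th variable, and let $\Delta^j_s=E^j_{s+1}-E^j_s$. Let $h$ run over the orthonormal tensor Haar basis, with the constant function included in each factor, and put $(S\phi)^2=\sum_h(\phi,h)^2h^2$. Recall that $\|S\phi\|_q\sim\|\phi\|_q$ for $1<q<\infty$. Throughout, $N$ is large in terms of $n$ and $p$, and
\[
m=\log N,\qquad \ell=\log m .
\]

The first lemma is of a well-known type; see \cite{W}.

\begin{lemma}\label{LPw}
{\rm(a)} If $1\le g\le N$, then $\int\sup_s|E^j_s\phi|^2g\le C_0m^n\int(S\phi)^2g$ for each $j$.

{\rm(b)} If $0\le f\le N$ and $0<t\le1$, then
\[
\sum_h\frac{(f,h)^2}{\av f_{\operatorname{supp}h}+t}\ls\log^n(N/t)\int f .
\]
\end{lemma}

\begin{proof}
For $n=1$ put $\phi^*=\sup_s|E_s\phi|$. The good-$\lambda$ inequality of \cite{CWW} states that, for small $\varepsilon$,
\[
|\{\phi^*>2t,\ S\phi\le\varepsilon t\}|\le Ce^{-c/\varepsilon^2}|\{\phi^*>t\}| .
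\]
If $\varepsilon^{-2}$ is a large multiple of $m$, it gives $g(\phi^*>2t)\le g(S\phi>\varepsilon t)+\frac18g(\phi^*>t)$, and (a) follows. For general $n$, apply this in the $j$th variable and then to the Haar coefficients in each remaining variable. The averaged weights stay between $1$ and $N$.

Let $X$ be the sum in (b), and put $\phi=\sum_h(f,h)h/(\av f_{\operatorname{supp}h}+t)$. By (a) for the weight $1+f/t$,
\[
X^2=\Big(\int f\phi\Big)^2\le\int f\int\phi^2(f+t)\ls X\log^n(N/t)\int f.\qedhere
\]
\end{proof}

The next lemma says that, up to powers of $m$, the function $f$ acts like a bounded function on the rectangles that meet $\{Mf\le2\}$.

\begin{lemma}\label{trace}
Let $0\le f\le N$, and let $\mathcal A$ be the family of rectangles that meet $\{Mf\le2\}$. There is $C_1=C_1(n)\ge1$ with the following properties.

{\rm(a)} $f(U)\ls m^{C_1}|U|$ for every union $U$ of members of $\mathcal A$.

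{\rm(b)} There is a real function $\tilde f$ with $\av{\tilde f}_R=\av f_R$ for all $R\in\mathcal A$ and $\int|\tilde f|^{2n+2}\ls m^{C_1}\int f$.
\end{lemma}

\begin{proof}
Let $\mathcal H$ be the span of the Haar functions whose support belongs to $\mathcal A$, and let $\Pi$ be the orthogonal projection onto $\mathcal H$. Since $\mathcal A$ is closed under enlargement, $\chi_R\in\mathcal H$ for $R\in\mathcal A$. Hence $\Pi$ preserves averages over members of $\mathcal A$. Also, $\phi\in\mathcal H$ implies $(S\phi)^2\in\mathcal H$ and $\int(S\phi)^2f\le2\|\phi\|_2^2$.

(a) Put $\phi_0=\Pi\chi_U$ and $\phi_j=2nC_0m^n(S\phi_{j-1})^2$ for $1\le j\le n$. By induction, $\phi_j\in\mathcal H$ and $\|\phi_j\|_q^q\ls_q m^{C(n,q)}|U|$ for $1<q<\infty$. Let
\[
\psi_j=\sup_s|E^j_s\phi_{j-1}|,\qquad Z_j=\{n\psi_j^2>\phi_j\},\qquad e_j=\psi_j\chi_{Z_j}.
\]
Lemma~\ref{LPw}(a), with $g=N$ on $Z_j$ and $g=1$ elsewhere, gives
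\[
N\|e_j\|_2^2\le C_0m^n\|\phi_{j-1}\|_2^2+\tfrac12N\|e_j\|_2^2 .
\]
Thus $N\|e_j\|_2^2\ls m^C|U|$. Moreover $\psi_j\le\frac1{4n}+\phi_j+e_j$. On any $R\in\mathcal A$ contained in $U$ we therefore have
\[
1=E^n_{s_n(R)}\cdots E^1_{s_1(R)}\phi_0\le\tfrac14+\phi_n+\sum_jMe_j .
\]
Consequently $f(U)\le2\int\phi_nf+16N\|\sum_jMe_j\|_2^2\ls m^C|U|$.

(b) Take $\tilde f=\Pi f$. Given a set $O$, let $U$ be the union of the members of $\mathcal A$ contained in $O$. Lemma~\ref{LPw}(b) for $f\chi_U$ with $t=1$, followed by (a), gives
\[
\sum_{\operatorname{supp}h\subset O}(\tilde f,h)^2\ls m^nf(U)\ls m^C\min\Big\{|O|,\int f\Big\}.
\]
Hence, if $\psi\ge0$ and $\|\psi\|_{(n+1)'}=1$,
\[
\int(S\tilde f)^2\psi\ls m^C\int_0^\infty\min\Big\{|\{M\psi>t\}|,\int f\Big\}dt\ls m^C\Big(\int f\Big)^{1/(n+1)} .
\]
The claim follows by duality.
\end{proof}

For a finite sequence of rectangles $R_i$ we put $Y_i=R_i\setminus\bigcup_{l<i}R_l$. We call $(R_i,\mu_i)$ an \emph{ordered family} if each $\mu_i$ is a nonnegative function supported in $Y_i$.

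\begin{lemma}\label{crude}
Let $(R_i,\mu_i)$ be an ordered family and $\phi$ a real function with $\av\phi_{R_i}>1$ for all $i$. Suppose that $\mu_i(Q)\le|Q|$ whenever $Q\subset R_i$ and $\av\phi_Q>\frac12\av\phi_{R_i}$. Then $\sum_i\mu_i(R_i)\ls\int|\phi|^{2n+2}$.
\end{lemma}

\begin{proof}
Let $\av\phi_Q\pm d_j(Q)$ be the averages of $\phi$ over the two halves of $Q$ in direction $j$, with $d_j(Q)=\infty$ if $s_j(Q)=L$. We split $R_i$ recursively. Each rectangle carries counters $t_1,\dots,t_n$, which are zero for $R_i$. We stop at $Q$ if $Q\cap Y_i=\emptyset$, if $\av\phi_Q\le\frac12\av\phi_{R_i}$, or if $Q$ is a cell. Otherwise we bisect $Q$ in a direction $j$ that minimizes $t_j+d_j(Q)^2$, and replace $t_j$ by this number.

Let $\tau_i(z)$ be the largest counter of the final rectangle containing $z$, and let $\tau_i=0$ outside $R_i$. The successive averages of $\phi$ form a martingale whose square function is at most $(n\tau_i)^{1/2}$. By Burkholder's inequality, the final rectangles of the second kind have total measure $\ls\int\tau_i^{n+1}$. Each satisfies $\mu_i(Q)\le2|Q|$, by the hypothesis for its parent. The other final rectangles meeting $Y_i$ are cells inside $Y_i$, to which the hypothesis applies. Hence
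\begin{equation}\label{cr1}
\mu_i(R_i)\ls|Y_i|+\int\tau_i^{n+1}.
\end{equation}

Fix $z$. Put $\Theta(z)=\sum_{j,s}(M\Delta^j_s\phi(z))^2$. For $R\ni z$ define $\theta(R)\in[0,\Theta(z)]^n$ by $\theta_j(R)=\sum_{s<s_j(R)}(M\Delta^j_s\phi(z))^2$. If $z\in Q$ and $s_j(Q)<L$, then $|d_j(Q)|\le M\Delta^j_{s_j(Q)}\phi(z)$. In particular $\tau_i\le\Theta$.

Suppose that $l<i$, $z\in R_l\cap R_i$ and $\tau_i(z)>0$. Let $Q\ni z$ be the rectangle whose bisection produced the value $\tau_i(z)$. Its counters satisfy $t_j+d_j(Q)^2\ge\tau_i(z)$ for every $j$. Since $Q$ meets $Y_i$, it is not contained in $R_l$, so $s_j(R_l)>s_j(Q)$ for some $j$. For this $j$,
\[
\theta_j(R_l)-\theta_j(R_i)\ge t_j+d_j(Q)^2\ge\tau_i(z).
\]
Thus the points $\theta(R_i)$ with $\tau_i(z)\ge r$ are $r$-separated, and there are at most $(1+\Theta(z)/r)^n$ of them. Integration against $r^ndr$ gives $\sum_i\tau_i^{n+1}\ls\Theta^{n+1}$.

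The vector-valued maximal inequality \cite{FS}, applied in each variable, and Burkholder's inequality give $\int\Theta^{n+1}\ls\int|\phi|^{2n+2}$. Since $\sum_i|Y_i|\le|\{M\phi>1\}|$, summing \eqref{cr1} proves the lemma.
\end{proof}

\section{A weak type estimate and proof of Theorem \ref{main}(i)}\label{s3}

The following result is proved in Section~\ref{s6}.

\begin{theorem}\label{key}
In the finite model, let $0\le f\le N$ and $w\ge0$ satisfy $\av w_R\le\max\{1,\av f_R^{-p}\}$ for every rectangle $R$. Then
\[
w(\{Mf>1\})\ls m^{n-1}\ell^{\gamma_0}\int f,\qquad\gamma_0=2n^3+2(n-1)(p+1).
\]
\end{theorem}

Theorem~\ref{key} and Lemma~\ref{trace}(a) extend to functions that are not constant on cells, by passing to cell averages. We use them in this form in the present section.

\begin{corollary}\label{var}
Let $\gamma=\gamma_0+3(p+1)$. Suppose that $f,w,V\ge0$ on $\mathbb R^n$ satisfy
\begin{equation}\label{hyp}
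\av w_R\le\nu\max\{1,\av{f\chi_{\{V\le\nu\}}}_R^{-p}\}
\end{equation}
for all rectangles $R$ and all $\nu>0$. Then
\[
w(\{\MR f>3\cdot6^n\})\ls\int_{\{f>1\}}\Phi_{n,\gamma}(f)V .
\]
\end{corollary}

\begin{proof}
We work in the finite model. We first show that, if $f\le N$, then
\begin{equation}\label{var1}
w(\{Mf>1\})\ls m^{n-1}\ell^{\gamma_0+p+1}\int fV .
\end{equation}
Hypothesis \eqref{hyp} persists when $f$ decreases or $V$ increases. We may therefore assume that $V>0$ and $\int fV<\infty$. It suffices to bound $w(\{1<Mf\le2\})$, since we can then sum the bounds for $2^{-r}f$, $r\ge0$.

This set is covered by the rectangles $R\in\mathcal A$ with $\av f_R>1$. For such an $R$, let $k$ be the least integer with $\av{f\chi_{\{V\le2^k\}}}_R>\frac14$. Let $D=\lceil C\ell\rceil$ with $C$ large.

If $\av{f\chi_{\{V>2^{k+D}\}}}_R\le\frac14$, then one of the functions $f_r=f\chi_{\{2^{r-1}<V\le2^r\}}$ has average greater than $1/(2D+2)$ on $R$. Theorem~\ref{key} applies to $(2D+2)f_r\le N^2$ and the weight $2^{-r}(2D+2)^{-p}w$. Summing over $r$, we bound the $w$-measure of the union of these rectangles by the right side of \eqref{var1}.

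Let $U_k$ be the union of the remaining rectangles with a given $k$. The strong maximal theorem gives $|U_k|\ls m^{n-1}f(\{V>2^{k+D}\})$. Theorem~\ref{key} for $4f\chi_{U_k\cap\{V\le2^k\}}$ and Lemma~\ref{trace}(a) then give
\[
w(U_k)\ls2^km^nf(U_k)\ls2^km^{C_1+2n}f(\{V>2^{k+D}\}).
\]
The sum over $k$ is $\ls2^{-D}m^{C_1+2n}\int fV\ls\int fV$. This proves \eqref{var1}.

For general $f$, put $N_0=1$, $N_a=\exp(e^a)$ and $f^a=f\chi_{\{N_{a-1}<f\le N_a\}}$ for $a\ge1$. Then $\{Mf>3\}\subset\bigcup_a\{M(a^2f^a)>1\}$. Apply \eqref{var1} to $a^2f^a$ and $a^{-2p}w$, and sum over $a$. On the support of $f^a$ we have $m\sim\log(e+f)$ and $\ell\sim a\sim\log\log(e^e+f)$, so the result follows.
\end{proof}

We shall use the equivalence
\begin{equation}\label{equiv}
\bar\Phi\in B^*_{p,\gamma}\iff\int_1^\infty\Phi_{n,\gamma}(s)\Big(\frac{\Phi^{-1}(s)}s\Big)^p\frac{ds}s<\infty .
\end{equation}
It follows from Fubini's theorem, because
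\[
\Big(\frac{\Phi^{-1}(s)}s\Big)^p\sim\bar\Phi^{-1}(s)^{-p}=p\int_{\{\bar\Phi(t)>s\}}\frac{dt}{t^{p+1}}
\]
and $\int_1^x\Phi_{n,\gamma}(s)\,ds/s\sim\Phi_{n,\gamma}(x)$ for $x\ge2$.

\begin{proof}[Proof of Theorem \ref{main}(i)]
We may take $K=1$ and $f\ge0$. Put $w=u^p$ and $V=(v\Phi^{-1}(f))^p$. If $\nu<\av w_R$, convexity gives, on $\{V\le\nu\}$,
\[
f\le\Phi(\nu^{1/p}/v)\le(\nu/\av w_R)^{1/p}\,\Phi(\av w_R^{1/p}/v).
\]
By \eqref{bump}, the last factor has average at most $1$ on $R$. Hence \eqref{hyp} holds. The same argument applies to $f/t$, so Corollary~\ref{var} yields
\[
w(\{\MR f>3\cdot6^nt\})\ls\int_{\{f>t\}}\Phi_{n,\gamma}(f/t)\,\Phi^{-1}(f/t)^p\,v^p .
\]
Integrate against $t^{p-1}dt$, substitute $s=f/t$, and use \eqref{equiv}.
\end{proof}

\section{Proof of Theorem \ref{main}(ii)}\label{s4}

We pair the binary digits of the two variables in opposite orders. This device also underlies Carleson's counterexample for product Carleson measures and the point sets in \cite{BCOR}.

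\subsection*{The dyadic construction}
Let $d\ge2$ be a power of $2$. The \emph{nodes} are the words of length $1,\dots,d$ in the alphabet $\{1,2,3,4\}$, viewed as a tree. Let $L$ be their number. Label the first $L$ binary digits of $x$ by the nodes in lexicographic order, with each word preceding its extensions. Label those of $y$ in the same way with the alphabet reversed. A node is \emph{open} at $(x,y)$ if its two digits agree, and \emph{closed} otherwise.

A dyadic rectangle $Q$ \emph{sees} a node if it fixes both digits of that node. On $Q$, the unseen nodes are independently open with probability $\frac12$. Ancestors of seen nodes are seen. For each leaf, every point lies in a rectangle that sees exactly the path to that leaf.

Given a downward path ending at $c$, list the left siblings of its nodes in the $y$-order and the right siblings in the $x$-order. A rectangle that sees $c$ sees an initial segment of each list, because the other digit of each such sibling precedes that of $c$.

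For a leaf $a$, let $w_a$ be $2^{4d}$ times the indicator of the event that the path to $a$ is open and its $3d$ siblings are closed. Put $w=4^{-d}\sum_aw_a$, so that $\int w=1$.

Define $k$ by $2^k=16d^2$. Call a node $b$ \emph{bad} if there are $r\ge1$, an open downward path of $r$ nodes starting at a child of $b$, and $s_1+s_2=r+k$, such that the first $s_1$ left siblings and the first $s_2$ right siblings of this path are closed.

Condition on a fixed path from $b$ to a leaf being open. At most $4^{r-e}$ paths of $r$ nodes share exactly $e$ nodes with it. So the conditional probability that $b$ is bad is at most
\[
\sum_{r=1}^d(3r+1)\sum_{e=0}^r4^{r-e}\,2^{e-r}\,2^{-r-k}\le8d^2\,2^{-k}=\tfrac12 .
\]
The same bound holds without the conditioning.

For $1\le i\le d$, let $E_i$ be the event that all nodes of length at most $i$ are open and no node of length $i$ is bad. Put $f_i=c_i\chi_{E_i}$, where $c_i$ is chosen so that $\int f_i=2^{-i}$. Distinct subtrees are independent, so $1\le c_i\le2^{3\cdot4^i}$. If $Q$ sees exactly an open path to a leaf, then $\av{f_i}_Q\ge\frac12$ for every $i$. Hence $f=\sum_if_i$ satisfies
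\begin{equation}\label{low}
\int(Mf)^pw\ge(d/2)^p .
\end{equation}

Let $T=64d^2$. We claim that, whenever $\av w_Q>0$,
\begin{equation}\label{claim}
\av{f_i}_Q\le2\min\{1,1/z_i\},\qquad z_i=2^i\av w_Q/T .
\end{equation}
Assume that $\av{f_i}_Q>0$. Then the seen nodes of length at most $i$ are open. Since $Q$ meets the support of $w$, they form a single path, of length $j\le i$.

If $j<i$, then $Q$ sees nothing else. So $\av w_Q=2^{-j}$ and $\av{f_i}_Q=2^{j-i}$, and \eqref{claim} holds.

If $j=i$ and the path ends at $b$, then
\[
\av{f_i}_Q=\mathbb P(b\text{ is not bad}\mid Q)/\mathbb P(b\text{ is not bad})\le2 .
\]
Let $c$, of length $i+r$, be the deepest seen node whose path is open. Let $s$ be the number of seen siblings of that path. They lie below $b$ and are closed. Since $Q$ meets $E_i$, we have $s<r+k$. Only leaves $a$ extending $c$ contribute to $\av w_Q$, and $Q$ sees at most $i+r+s+3$ of the nodes defining $w_a$. Therefore
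\[
\av w_Q\le4^{-i-r}2^{i+r+s+3}\le2^{-i}T .
\]
Thus $z_i\le1$, and \eqref{claim} holds again.

\subsection*{The Young function}
Fix $0<\varepsilon<p-4-\gamma$. Put $\omega(s)=\Phi_{2,\gamma}(s)/s$ and $\varphi(t)=\min\{t,t^{1/2}\}$. For each $d$ and $i$, define $\alpha_i$ by $\alpha_i^p=d^{-1-\varepsilon}c_i^{p-1}/\omega(c_i)$. Let
\[
\psi(s)=\max\Big\{s^{1/2},\ \sup_{d,i}\alpha_i\varphi(s/c_i)\Big\}.
\]
Since $p>2$, we have $\int_1^\infty\varphi(s/c)^ps^{-p}\omega(s)\,ds\ls c^{1-p}\omega(c)$ for $c\ge1$. Hence
\[
\int_1^\infty\psi(s)^ps^{-p}\omega(s)\,ds\ls1+\sum_{d=2,4,8,\dots}d^{-\varepsilon}<\infty .
\]
The function $\psi$ increases and $\psi(s)/s$ decreases. So $\psi$ is finite, and its least concave majorant is at most $2\psi$. Also $\psi(s)\sim s^{1/2}$ for $s\le1$. Let $\Phi$ be the inverse of this majorant. It is a Young function, and $\bar\Phi\in B^*_{p,\gamma}$ by \eqref{equiv}.

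For fixed $d$ put $\nu_i=\alpha_i(2^i/T)^{1/p}$ and $\sigma=\sum_i\nu_i\chi_{E_i}$. We have $\|\chi_{E_i}\|_{\Phi,Q}=1/\Phi^{-1}(c_i/\av{f_i}_Q)$. Thus \eqref{claim} gives, for every dyadic $Q$ with $\av w_Q>0$,
\begin{equation}\label{dybump}
\av w_Q^{1/p}\|\sigma\|_{\Phi,Q}\le2\sum_iz_i^{1/p}\min\{1,z_i^{-1/2}\}\le C_p .
\end{equation}
On the other hand, $\omega(c_i)\ls4^id^\gamma$, so
\begin{equation}\label{up}
\int_{\{f>0\}}(f/\sigma)^p\le\sum_i|E_i|(c_i/\nu_i)^p=Td^{1+\varepsilon}\sum_i4^{-i}\omega(c_i)\ls d^{4+\gamma+\varepsilon}.
\end{equation}
The quotient of the integrals in \eqref{low} and \eqref{up} tends to infinity with $d$.

\subsection*{Passage to all rectangles}
We use a simple form of Nazarov's remodeling. Let $B$ be a large even integer. Let $\pi(x)$ be the dyadic interval of generation $L$ with digits $r_j(x)=\lfloor2B^jx\rfloor\bmod2$, $0\le j<L$. Put
\[
F=\{x\in[0,1):\operatorname{dist}(B^jx,\tfrac12\mathbb Z)\ge1/B\text{ for }0\le j<L\}.
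\]
For a function $g$ in the model, let $g^\sharp(x,y)=g(\pi x,\pi y)\chi_{F\times F}(x,y)$.

On a $B$-adic interval of length $B^{-j}$, the digits $r_0,\dots,r_{j-1}$ are constant and the others are independent and uniform. Let $I$ be any interval with $B^{-j-1}\le|I|<B^{-j}$, $0\le j<L$. The gaps of $F$ make $r_0,\dots,r_{j-1}$ constant on $I\cap F$. Moreover, $I$ is covered by $B$-adic intervals of length $B^{-j-1}$ and total length at most $3|I|$. So the image of $\chi_{I\cap F}\,dx/|I|$ under $\pi$ is at most $6$ times the uniform distribution on one dyadic interval. This is also true, trivially, if $|I|\ge1$ or $|I|<B^{-L}$.

Consequently, for every rectangle $R$ there is a dyadic $Q$ with $\av{g^\sharp}_R\le36\av g_Q$ for all $g\ge0$. Thus $(w^\sharp,\sigma^\sharp)$ satisfies the bound \eqref{dybump} on all rectangles, with a constant independent of $d$ and $B$. Estimate \eqref{up} persists. Without the cutoff to $F\times F$, estimate \eqref{low} persists too, by averaging over products of $B$-adic intervals. Since $|F|\to1$ as $B\to\infty$, $w$ is bounded, and $\MR$ is bounded on $L^p$, it holds for $f^\sharp$ and $w^\sharp$ up to a factor $\frac12$ when $B$ is large.

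Finally, replace $(w^\sharp,\sigma^\sharp)$ by $(\theta^pw^\sharp,\sigma^\sharp/\theta)$, with $\theta$ so small that the first weight is at most $1$. This changes neither the bump constant nor the quotient above. Translate the example with $d=2^j$ to $[t_j,t_j+1]^2$ and call it $(w_j,\sigma_j)$. Let $t_j$ increase so fast that $\|\sigma_1+\dots+\sigma_j\|_{\Phi,R}\le1$ for every rectangle that meets the $j$th square and an earlier one. Then $u^p=\sum_jw_j$ and $v^{-1}=1+\sum_j\sigma_j$ satisfy \eqref{bump}, while $\MR$ is unbounded from $L^p(v^p)$ to $L^p(u^p)$. \qed

\section{Proof of the Fefferman--Stein inequality}\label{s5}

The two lemmas of this section concern the finite model in dimension $d\ge0$. We call an ordered family \emph{admissible for} $f\ge0$ if $M\mu_i\le1$ on $\{f>0\}$ for each $i$ separately. Let $h_Q$ be the Haar function of $Q$ that has cancellation in every variable. The first proof uses a martingale form of Merryfield's summation by parts; compare the inequality of Rey reproduced in \cite[Lemma 2.1]{LLWW}.

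\begin{lemma}\label{cacc}
If $(R_i,\mu_i)$ is admissible for $f$ and $1<q\le2$, then
\[
\sum_i\sum_{Q\subset R_i}(\mu_i,h_Q)^2\av f_Q^q\le(Cq')^d\int f^q .
\]
\end{lemma}

\begin{proof}
If $d=0$, only $\mu_1$ can be nonzero and the claim is trivial. For $d\ge1$ write $R_i=I_i\times J_i$, where $J_i$ is an interval in the last variable $y$, and put $f_s=E^d_sf$. Fix $i$ and $I\subset I_i$. For $s\ge s_d(R_i)$, consider on $J_i$ the martingales
\[
X_s(y)=(E^d_s\mu_i(\cdot,y),h_I),\qquad F_s(y)=\av{f_s(\cdot,y)}_I .
\]
If $(X_{s+1},F_{s+1})=(X_s,F_s)\pm(a,b)$, then
\begin{align*}
E_s(X_{s+1}^2F_{s+1}^q)-X_s^2F_s^q&\ge a^2F_s^q-C|X_sab|F_s^{q-1}\\
&\ge\tfrac12a^2F_s^q-CX_s^2F_s^{q-2}b^2 .
\end{align*}
Define $g_s\ge0$ by $g_s^q=f_s^{q-2}(f_{s+1}-f_s)^2$ for $s<L$, with $g_s=0$ where $f_s=0$, and put $g_L=f$. H\"older's inequality gives $F_s^{q-2}b^2\le\av{g_s(\cdot,y)}_I^q$. Summing in $s$, we obtain
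\[
\sum_{J\subset J_i}(\mu_i,h_{I\times J})^2\av f_{I\times J}^q\ls\sum_{s=s_d(R_i)}^L\int_{J_i}X_s(y)^2\av{g_s(\cdot,y)}_I^q\,dy .
\]
For fixed $s$ and $y$, the pairs $(I_i,E^d_s\mu_i(\cdot,y))$ with $y\in J_i$ and $s_d(R_i)\le s$ form an ordered family admissible for $g_s(\cdot,y)$. By induction, the sum over $i$ and $I$ is $\ls(Cq')^{d-1}\sum_s\int g_s^q$. Finally, Taylor's formula gives $\int g_s^q\ls q'\int(f_{s+1}^q-f_s^q)$ for $s<L$, and this telescopes.
\end{proof}

\begin{lemma}\label{linear}
If $f$ takes values in $\{0\}\cup[1,N]$ and $(R_i,\mu_i)$ is admissible for $f$, then
\[
\sum_{i:\,\av f_{R_i}>1/N}\mu_i(R_i)\av f_{R_i}\ls m^d\int f .
\]
\end{lemma}

\begin{proof}
We use induction on $d$, the case $d=0$ being trivial. Discard the indices that do not appear in the sum, and let $\delta=N^{-4d-4}$. For each $i$, as long as some $R\subset R_i$ with $\av f_R>\frac12\av f_{R_i}$ carries remaining $\mu_i$-mass greater than $\delta|R|$, remove that mass and assign it to $R$. By Lemma~\ref{crude} with $\phi=Nf$, the leftover masses contribute $\ls\int f$. The removed pieces form a new admissible ordered family. So it suffices to bound $\sum_i\mu_i(R_i)\av f_{R_i}$ when $\mu_i(R_i)>\delta|R_i|$ and $\av f_{R_i}>1/(2N)$ for all $i$.

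Fix $(R,\mu)=(R_i,\mu_i)$. For $G\subset\{1,\dots,d\}$, let $E_G$ average over the sides of $R$ indexed by $G$. Expanding $\prod_j(\mathrm{Id}-E_{\{j\}})$ gives
\begin{equation}\label{ie}
\mu(R)\av f_R\le\sum_{Q\subset R}|(f,h_Q)(\mu,h_Q)|+\sum_{|G|<d}\int_R\mu\,E_Gf .
\end{equation}
In the last sum, the part where $E_Gf\le N^{-2}$ is at most a quarter of the left side. The rest, summed over $i$, is $\ls m^{d-1}\int f$ by the induction hypothesis on slices, with $N^2$ in place of $N$.

Next consider the $Q\subset R$ with $t<\av f_Q\le2t$, for small $t$, and let $U$ be their union. Solyanik's estimate \cite{So} states that $|\{M\chi_E>1-t\}\setminus E|\ls t^{1/d}|E|$ for small $t$. Applied to $E=R\cap\{f=0\}$, it gives $f(U)\ls Nt^{1/d}|R|$. Use Lemma~\ref{LPw}(b) for $f\chi_U$, and Lemma~\ref{cacc} for $f\chi_R$ with $q=1+1/\log(N/t)$. The sums over these $Q$ then satisfy
\[
\sum(f,h_Q)^2\ls t^{1+1/d}N\log^d(N/t)|R|,\qquad\sum(\mu,h_Q)^2\ls t^{-1}N\log^d(N/t)|R| .
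\]
Apply the Cauchy--Schwarz inequality and sum over dyadic $t$. If $C$ is large, the terms of \eqref{ie} with $\av f_Q\le N^{-C}$ total at most $\delta|R|/(8N)$. This is again at most a quarter of the left side.

It remains to sum over $i$ and over $Q\subset R_i$ with $\av f_Q>N^{-C}$. Each $Q$ gives a nonzero term for at most one $i$. So this sum is at most
\[
\Big(\sum_Q\frac{(f,h_Q)^2}{\av f_Q}\Big)^{1/2}\Big(\sum_i\sum_{Q\subset R_i}(\mu_i,h_Q)^2\av f_Q\Big)^{1/2},
\]
with the same restriction on $Q$. Both sums are $\ls m^d\int f$, by Lemma~\ref{LPw}(b) and by Lemma~\ref{cacc} with $q=1+1/m$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{FS}]
For \eqref{endpoint} it suffices to prove $w(\{Mf>9\})\ls\int\Phi_n(f)V$ in the finite model, where $V=Mw>0$. By Jensen's inequality we may take $f\ge0$ constant on cells. As in \cite{CF}, list the rectangles $R_i=I_i\times J_i$ with $\av f_{R_i}>9$ by nonincreasing length of the last side $J_i$. Then $Y_i=Y_i'\times J_i$ for some $Y_i'\subset I_i$.

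Let $N_a$ and $f^a$ be as in the proof of Corollary~\ref{var}, and put $f^{a,k}=f^a\chi_{\{2^{k-1}<V\le2^k\}}$. For fixed $y$, the rectangles $I_i$ with $y\in J_i$ and the functions $2^{-k}\chi_{Y_i'}(x)\av{w(x,\cdot)}_{J_i}$ form an ordered family admissible for $f^{a,k}(\cdot,y)$. Apply Lemma~\ref{linear} with $d=n-1$, integrate in $y$, and sum over $a$ and $k$. This gives
\[
\sum_iw(Y_i)\sum_{a,k}\big(\av{f^{a,k}}_{R_i}-N_a^{-1}\big)_+\ls\int\Phi_n(f)V ,
\]
which takes care of all $i$ for which the inner sum exceeds $1$.

For any other $R=R_i$, there is an $a$ with $\sum_k\min\{\av{f^{a,k}}_R,N_a^{-1}\}>4a^{-2}$. Put $D=\lfloor N_a/a^2\rfloor$. Choosing the first $k$ at which the partial sum exceeds $a^{-2}$, we see that both $f^a\chi_{\{V\le2^k\}}$ and $f^a\chi_{\{V>2^{k+D}\}}$ have average greater than $a^{-2}$ on $R$. Let $U$ be the union of these rectangles for given $a$ and $k$. Theorem~\ref{key} (with $p=2$) for $a^2f^a\chi_{U\cap\{V\le2^k\}}$, followed by the $L^2$ bound for $M$, gives
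\[
w(U)\ls2^kN_a^2|U|\ls2^kN_a^4\,f^a(\{V>2^{k+D}\}).
\]
The sum over $k$ is $\ls N_a^42^{-D}\int f^aV\ls\int f^aV$. Summing over $a$ proves \eqref{endpoint}.

For \eqref{FSp}, put $g=\Psi(|f|/t)$. Then $\{M^{\mathcal R}_\Psi f>t\}\subset\{\MR(g\chi_{\{g>1/2\}})>\frac12\}$. Apply \eqref{endpoint}, integrate against $t^{p-1}dt$, and use $\Psi\in B_p^*$.
\end{proof}

\section{Proof of the weak type estimate}\label{s6}

We prove Theorem~\ref{key}, using only Section~\ref{s2}. As before, we may assume that $w$ vanishes outside $\{1<Mf\le2\}$. Then $w(Q)=0$ for $Q\notin\mathcal A$, and in particular whenever $\av f_Q>2$.

Let $\delta=m^{-C_1}$. Go through the rectangles with $\av f_R>\frac12$ by nonincreasing length of the last side. Select $R$ if the part of $R$ outside the previously selected rectangles has $w$-measure greater than $\delta|R|$. We obtain a sequence $R_i$ with
\begin{equation}\label{sel}
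w(Y_i)>\delta|R_i| .
\end{equation}
The restriction $w'$ of $w$ to the complement of $\bigcup_iR_i$ satisfies $w'(Q)\le\delta|Q|$ whenever $\av{\tilde f}_Q>\frac12$, where $\tilde f$ comes from Lemma~\ref{trace}(b). Its support is covered by rectangles with $\av{\tilde f}_R>1$. So Lemma~\ref{crude} gives $\int w'\ls\delta\int|\tilde f|^{2n+2}\ls\int f$. It remains to bound $\sum_iw(Y_i)$.

We need a standard fact (see \cite{G}). Let $(\mathcal G_s)$ be a filtration, and let $0\le X_s\le c$ be $\mathcal G_{s+1}$-measurable with $\EE[\sum_{s\ge r}X_s\mid\mathcal G_r]\le c$ for all $r$. Then
\begin{equation}\label{garsia}
\EE\Big(\sum_sX_s\Big)^k\le k!\,(2c)^k,\qquad\mathbb P\Big(\sum_sX_s>4cx\Big)\le2e^{-x}.
\end{equation}
The first bound follows by expanding the power and conditioning successively, and it implies the second.

\subsection*{Recording the oscillations of $f$}
Put
\[
\lambda=\ell^{4n},\qquad\eta_j=\tfrac12\ell^{-2j},\qquad\kappa_1=\lceil\delta^{-2}\rceil,\qquad\kappa_{j+1}=\kappa_j^4 .
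\]
For $j=1,\dots,n-1$ in turn, we attach to each point a random set of generations, called its \emph{$j$-ticks}. We also construct a random partition $\mathcal P_j$ of the cube, with numbers $q_P>0$ such that
\begin{equation}\label{q}
\sum_{P\in\mathcal P_j}q_P\le1/N,\qquad\log(N/q_P)\le\kappa_{j+1}.
\end{equation}
The partition $\mathcal P_0$ is trivial, with $q_P=1/N$.

Given $\mathcal P_{j-1}$, write $\kappa=\kappa_j$. Take new independent random variables $\rho_s$, uniform in $(0,1)$, and $H_s$, uniform in $\{1,\dots,\kappa^{10}\}$, for $0\le s\le L$. For $P\in\mathcal P_{j-1}$ put
\[
g^P_s=q_P+E^j_s(f\chi_P),\qquad\xi^P_s=|g^P_{s+1}-g^P_s|/g^P_s\quad(s<L),\qquad\xi_L^P=0 .
\]
The increments are dyadic, so $E^j_s\xi^P_s=\xi^P_s$. We say that the pair $(P,z)$ \emph{ticks at} $s$ if $\lambda\xi^P_s(z)^2>\rho_s$ or $s=L$. The $j$-ticks of $z$ are those of the pair with $P\ni z$. Let $T_j(z)$ be their number.

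The \emph{label} of $z$ is the set of values $H_s$, where $s$ runs over the last $\kappa^3$ of its $j$-ticks, or over all of them if there are fewer. We obtain $\mathcal P_j$ by splitting each $P$ according to the label. The piece with label $\Lambda$ receives the number $e^{-1}\kappa^{-10|\Lambda|}q_P$. Then \eqref{q} holds, since $\sum_\Lambda\kappa^{-10|\Lambda|}\le e$ and $|\Lambda|\le\kappa^3$. The labels record the ticks approximately, using a number of pieces that does not depend on $L$.

\begin{lemma}\label{count}
$\EE\int f\,T_1\cdots T_{n-1}\ls m^{n-1}\ell^{2n^3}\int f$.
\end{lemma}

\begin{proof}
The function $\Psi(x)=x\log(x/q_P)$ is nonnegative for $x\ge q_P$ and satisfies $E^j_s\Psi(g^P_{s+1})-\Psi(g^P_s)\ge\frac12g^P_s(\xi^P_s)^2$. Also $\Psi(g_L^P)\ls\log(N/q_P)f\chi_P$. Hence
\begin{equation}\label{ent}
E^j_r\sum_{s\ge r}g^P_s(\xi^P_s)^2\ls\log(N/q_P)\,E^j_r(f\chi_P).
\end{equation}

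Fix $\mathcal P_{j-1}$ and $P$, and consider the normalized measure $f\chi_P\,dz\,d\mathbb P$. Let $\mathcal G_r$ be generated by the variables other than $z_j$, the first $r$ digits of $z_j$, and the $\rho_s$ with $s<r$. By \eqref{ent}, the conditional expectation of the number of ticks $s\ge r$ is $\ls\lambda\log(N/q_P)$. So \eqref{garsia} applies.

Let $b_j(z)=\log(N/q_P)$ for $z\in P\in\mathcal P_j$, and take $L^n$ norms with respect to the normalized measure $f\,dz\,d\mathbb P$. We have shown that $\|T_j\|\ls\lambda\|b_{j-1}\|$. By construction, $b_0=2m$ and $b_j\le b_{j-1}+C\ell T_j$. Therefore $\|T_j\|\ls(\lambda\ell)^jm$. H\"older's inequality finishes the proof, since $(4n+1)n(n-1)/2\le2n^3$.
\end{proof}

The next lemma is the central step. It subdivides a rectangle in one direction until a substantial part of $f$ has ticked, while losing almost none of $w$.

\begin{lemma}\label{step}
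Fix $j<n$ and $\mathcal P_{j-1}$. Let $Q$ be a rectangle and $G$ a union of members of $\mathcal P_{j-1}$ with $\av{f\chi_G}_Q\ge\eta_{j-1}$. There is a random family of disjoint rectangles $Q'\subset Q$, differing from $Q$ only in the $j$th side, and for each of them a union $G'\subset G$ of members of $\mathcal P_j$, such that:
\begin{itemize}
\item[(a)] $\av{f\chi_{G'}}_{Q'}\ge\eta_j$;
\item[(b)] $\EE\,w(Q\setminus\bigcup Q')\ls\eta_{j-1}^{-p}\delta^2|Q|$;
\item[(c)] $\EE\sum_{Q'}f(\{z\in Q'\cap G':z\text{ has no $j$-tick in }[s_j(Q),s_j(Q')]\})\ls\delta^2|Q|$.
\end{itemize}
\end{lemma}

\begin{proof}
If $\av f_Q>2$, take the empty family. Otherwise write $\eta=\eta_{j-1}$, $\kappa=\kappa_j$ and $s_0=s_j(Q)$. Write $Q=I\times J$, where $J$ is the $j$th side. Choose $y$ uniformly in $J$. For $s\ge s_0$ let $Q_s=I\times J_s$, where $J_s\ni y$ has generation $s$. Let $\mathcal G_s$ be generated by $J_s$ and the $\rho_r$ with $r<s$. Only generations $s\ge s_0$ are considered below.

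For a function $\zeta$ of the pairs $(P,x)$, write
\[
[\zeta]=\sum_{P\subset G}\frac1{|I|}\int_I\zeta^P(x,y)\,dx .
\]
Thus $[g_s]$ exceeds $\av{f\chi_G}_{Q_s}$ by a constant that is at most $1/N$. Put $e_s=[g_s\xi_s^2]$. By \eqref{q} and \eqref{ent}, $\EE\sum_se_s\ls\kappa$.

Call $s$ \emph{large} if $[g_s\chi_{\{\text{ticks at }s\}}]>\kappa^{-3}$. By Markov's inequality, the expected number of large generations is $\ls\lambda\kappa^4\le\kappa^5$. We \emph{mark} a pair at its first tick in a large generation. Put
\[
B_s=[g_s\chi_{\{\text{marked before }s\}}],\qquad a_s=[g_s\chi_{\{\text{marked at }s\}}] .
\]
Let $\tau$ be the first $s$ at which one of the following occurs:
\begin{enumerate}
\item $\av f_{Q_s}>2$;
\item $\av{f\chi_G}_{Q_s}<\eta/2$;
\item neither of the above holds, and $B_s+a_s\ge3\eta_j$.
\end{enumerate}
Every pair ticks at $L$, so $\tau\le L$. For fixed $(\rho_s)$, the rectangles $Q_\tau$ partition $Q$. The hypothesis of Theorem~\ref{key}, applied to $Q$ or to the parent of $Q_\tau$, gives
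\begin{equation}\label{wbd}
\av w_{Q_\tau}\le2(2/\eta)^p .
\end{equation}
In case (1) we have $w(Q_\tau)=0$.

\emph{Case (2) has probability $\ls1/\kappa$.} For $s<\tau$, the quantity $B_{s+1}$ has mean $B_s+a_s$ given $\mathcal G_s$ and $\rho_s$, and $B_{s+1}\le2(B_s+a_s)\le6\eta_j$. Hence $\EE[\sum_{r\le s<\tau}a_s\mid\mathcal G_r]\le6\eta_j$. Put
\[
a_s'=\min\{a_s,3\eta_j\}\chi_{\{s\le\tau\}},\qquad a_s''=\EE[a_s'\mid\mathcal G_s].
\]
Both sequences satisfy the hypotheses of \eqref{garsia} with $c=9\eta_j$. Since $\log\kappa\ls\ell$, outside an event of probability $\ls1/\kappa$ we have
\begin{equation}\label{good}
\sum_sa_s'+\sum_sa_s''\le C\eta_j\ell,\qquad\sum_se_s\le\kappa^2 .
\end{equation}

The unmarked mass $U_s=[g_s]-B_s$ satisfies $U_{s+1}=U_s-a_s\pm c_s$. Here $c_s$ is determined by $\mathcal G_s$ and $\rho_s$, the sign is conditionally uniform, and
\[
0\le c_s\le[g_s\xi_s\chi_{\{\text{not marked at or before }s\}}].
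\]
Let $s<\tau$. Then $[g_s]\le3$, and so $\EE[a_s\mid\mathcal G_s]\le a_s''/\eta_j$. There is a $\mathcal G_s$-measurable $\rho^*\in[0,1]$ such that $s$ is large exactly when $\rho_s<\rho^*$.

A previously unmarked pair with $\lambda\xi_s^2\le\rho^*$ is marked at $s$ with conditional probability $\lambda\xi_s^2$. These pairs therefore contribute at most $a_s''/(\eta_j\lambda)$ to $[g_s\xi_s^2]$. The pairs with $\lambda\xi_s^2>\rho^*$ are all marked at or before $s$ if $\rho^*=1$. If $\rho^*<1$, their total mass is at most $\kappa^{-3}$. The Cauchy--Schwarz inequality now gives
\[
c_s\le\Big(\frac{3a_s''}{\eta_j\lambda}\Big)^{1/2}+(\kappa^{-3}e_s)^{1/2}.
\]
On the event \eqref{good} it follows that $\sum_{s<\tau}c_s^2\ls\ell/\lambda$ and $\sum_{s<\tau}a_s\le\eta/4$. In case (2) we also have $U_\tau-U_{s_0}\le-\eta/2$, and hence $\sum_{s<\tau}\pm c_s\le-\eta/4$. By the Azuma--Hoeffding inequality, these events occur together with probability at most $\exp(-c\eta^2\lambda/\ell)\le1/\kappa$. This proves the assertion.

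\emph{Construction of the family.} In case (3), let $Q'=Q_\tau$ and let $\Sigma$ be the set of large generations in $[s_0,\tau]$. The points of $Q'\cap G$ that have a $j$-tick in $\Sigma$ carry $f$-mass at least $(3\eta_j-1/N)|Q'|\ge2\eta_j|Q'|$.

Let $Z$ be the set of points of $Q$ with more than $\kappa^3$ ticks $s\ge s_0$ in direction $j$. By \eqref{ent}, $\EE f(Z)\ls\lambda\kappa^{-2}|Q|$. We keep $Q'$ if $|\Sigma|\le\kappa^6$ and $\av{f\chi_Z}_{Q'}\le\eta_j$. By Markov's inequality, the rectangles of type (3) that are not kept have expected total measure $\ls|Q|/\kappa$. Together with the bound for case (2) and \eqref{wbd}, this proves (b).

Let $G'$ be the set of points of $G$ whose label contains $H_s$ for some $s\in\Sigma$. It contains every point of $(Q'\cap G)\setminus Z$ with a $j$-tick in $\Sigma$. This proves (a).

The ticks, the rectangles $Q'$ and the sets $\Sigma$ do not depend on $(H_s)$. So a point of $Q'$ with no $j$-tick in $\Sigma$ belongs to $G'$ with conditional probability at most $\kappa^3\kappa^6/\kappa^{10}=1/\kappa$. Since $f(Q)\le2|Q|$, this proves (c).
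\end{proof}

\begin{proof}[End of the proof of Theorem \ref{key}]
Fix $i$. Apply Lemma~\ref{step} with $j=1$, $Q=R_i$ and $G=[0,1)^n$. Apply it with $j=2$ to each resulting pair $(Q',G')$, and continue up to $j=n-1$. Write $\eta=\eta_{n-1}$, and retain the final pairs $(Q,G)$ for which $Q$ meets $Y_i$. By (b) and \eqref{sel},
\[
\EE\sum_Qw(Q)\ge w(Y_i)-C\eta^{-p}\delta^2|R_i|\ge\tfrac12w(Y_i).
\]
By (a) and the hypothesis on $w$, we have $f(Q\cap G)\ge\eta|Q|\ge\eta^{p+1}w(Q)$.

Let $\Gamma_i$ be the set of $z\in R_i$ with the following property. There are $j$-ticks $t_j$ of $z$, $1\le j<n$, such that the rectangle through $z$ of generations $(t_1,\dots,t_{n-1},s_n(R_i))$ lies in $R_i$ and meets $Y_i$. Every point of a retained set $Q\cap G$ belongs to $\Gamma_i$, unless it lies in one of the exceptional sets in (c). Hence
\[
\EE f(\Gamma_i)\ge\tfrac12\eta^{p+1}w(Y_i)-C\delta^2|R_i|\ge\tfrac14\eta^{p+1}w(Y_i).
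\]

At a given point $z$, the same tuple $(t_j)$ cannot serve two indices $l<i$. Indeed, $s_n(R_i)\ge s_n(R_l)$, so the rectangle attached to $i$ would lie in the one attached to $l$. It would then lie in $R_l$ and miss $Y_i$. Thus $\sum_i\chi_{\Gamma_i}\le T_1\cdots T_{n-1}$, and Lemma~\ref{count} gives
\[
\sum_iw(Y_i)\ls\eta^{-p-1}m^{n-1}\ell^{2n^3}\int f\ls m^{n-1}\ell^{\gamma_0}\int f.\qedhere
\]
\end{proof}

\end{document}
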